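# The Hodge standard conjecture for all powers of a K3 surface of Picard number other than 2, 4, 6, 10

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ito, Ito and Koshikawa proved the Hodge standard conjecture for the square of a K3 surface, and for all powers when the geometric Picard number $\rho$ is at least 17. We prove it for all powers and all $\ell$ when $\rho$ is odd or $\rho\ge16$. For $\rho=8,12,14$ we prove it for all powers modulo numerical equivalence, and $\ell$-adically for a set of primes of density at least $1/2$. There is no restriction on the base field, the characteristic or the height.

## 1. Introduction

Let $V$ be a smooth projective variety with an ample class $\omega$, and let $\ell$ be a prime invertible on $V$. Let $A^i_\ell(V)$ be the $\mathbb Q$-space of algebraic classes in $H^{2i}(V_{\bar k},\mathbb Q_\ell(i))$. For $2i\le\dim V$, consider the quadratic form
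$$\alpha\mapsto(-1)^i\alpha^2\omega^{\dim V-2i}\quad\text{on}\quad\{\alpha\in A^i_\ell(V):\alpha\,\omega^{\dim V-2i+1}=0\}.$$
The Hodge standard conjecture $\mathrm{Hdg}_\ell(V)$ says that this form is positive definite for all $i$ and $\omega$. We write $\mathrm{Hdg}_{\rm num}(V)$ for the statement that it is positive semidefinite.

Products of surfaces satisfy the Lefschetz standard conjecture. For them, $\mathrm{Hdg}_{\rm num}$ is therefore equivalent to positive definiteness modulo numerical equivalence, and does not depend on $\ell$. Moreover, $\mathrm{Hdg}_\ell$ implies that $\ell$-adic homological and numerical equivalence agree [Kl]. Both statements hold in characteristic 0, so we work in characteristic $p>0$.

### Previous results

Let $X$ be a K3 surface of geometric Picard number $\rho$.

* Ito, Ito and Koshikawa [IIK] proved $\mathrm{Hdg}_\ell(X^2)$. They proved $\mathrm{Hdg}_\ell(X^n)$ for all $n$ if $\rho\ge17$, if $X$ is ordinary, or if $X$ is a *neat* K3 surface over a finite field.
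* Ancona and Marmora [AM] proved that the predicted signature is correct modulo 4 for products of K3 surfaces over finite fields.
* For abelian varieties, the numerical conjecture was proved for fourfolds by Ancona [An] and for powers of threefolds by Agugliaro [Ag]. The preprint [OAI] on the Hodge conjecture for CM abelian varieties gives it for all abelian varieties, by Milne [Mi1].

To transfer results from abelian varieties to K3 surfaces one needs the Kuga–Satake correspondence to be algebraic. This is known for special families, such as those in [Fl]. Two companion preprints of [OAI] claiming it for all K3 surfaces were withdrawn on 7 October 2026. We use neither those preprints nor [OAI].

To my knowledge, $\rho\ge17$ has remained the best condition on the Picard number that gives the conjecture for all powers, even numerically.

### New results

**Theorem 1.** *Let $X$ be a K3 surface over any field of characteristic $p>0$, with geometric Picard number $\rho$.*

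1. *If $\rho$ is odd or $\rho\ge16$, then $\mathrm{Hdg}_\ell(X^n)$ holds for all $n$ and all $\ell\ne p$.*
2. *If $\rho\in\{8,12,14\}$, or if $X$ has height 7, then $\mathrm{Hdg}_{\rm num}(X^n)$ holds for all $n$. There is also an imaginary quadratic field $E$ such that $\mathrm{Hdg}_\ell(X^n)$ holds for all $n$ and all $\ell\neq p$ not split in $E$.*

*In particular, $\mathrm{Hdg}_{\rm num}$ holds for all powers of $X$ whenever $\rho\notin\{2,4,6,10\}$.*

I do not prove the conjecture for all K3 surfaces with $\rho\in\{2,4,6,10\}$, nor for every $\ell$ in part (2). The next two theorems, which imply Theorem 1, give sufficient conditions in every Picard number.

Let $Y$ be a K3 surface over a sufficiently large finite field. The characteristic polynomial of Frobenius on its transcendental cohomology is $Q^e$, with $Q$ irreducible. Let $\delta$ be the number of independent multiplicative relations among the roots of $Q$, other than $\alpha\bar\alpha=1$; see §3. Neatness means $\delta=0$.

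**Theorem 2.** *Suppose that $\delta=1$ and $e$ is odd. Then the conclusions of Theorem 1(2) hold for $Y$. If moreover $\rho(Y)=16$, then $\mathrm{Hdg}_\ell$ and the Tate conjecture hold for all powers of $Y$ and all $\ell\ne p$.*

This settles the non-neat surfaces of [IIK, Example 5.10].

Now let $X$ be defined over a finitely generated field $k$. A *specialization* of $X$ is a closed fibre of a smooth projective model over a smooth variety over a finite field, whose function field is a finite extension of $k$.

**Theorem 3.** *$\mathrm{Hdg}_\ell(X^n)$ holds for all $n$ in each of the following cases.*

1. *Every specialization of $X$ has larger geometric Picard number than $X$.*
2. *The identity component of the $\ell$-adic monodromy group acts absolutely irreducibly on the transcendental cohomology of $X$.*

### Method and credit

We first encode the conjecture for all powers of $Y$ in one character $\tau$ with values in $\mathbb R^\times$. This does not require knowing which Tate classes are algebraic.

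For Theorem 2 we determine the sign of $\tau$ by Hilbert reciprocity. This is Ancona's method [An, AM], applied to abelian varieties with one Frobenius relation in [Ko, Ag]. In our case the $p$-adic computation is short, and we do it directly. The use of non-split primes follows Clozel [Cl] and Milne [Mi2].

For Theorem 3 we use Serre's Frobenius tori [Se]. The new step shows that the monodromy group forces the signs to be correct, even when $\delta>1$ and reciprocity does not suffice.

## 2. Preliminaries

Cycles and Néron–Severi groups are taken over an algebraically closed field, with rational coefficients. Let $T(X)\subset H^2(X_{\bar k},\mathbb Q_\ell(1))$ be the orthogonal complement of $\mathrm{NS}(X)$. Let $b$ be **minus** the cup product on $H^2$. We also write $b$ for its tensor powers.

**Lemma 2.1.** *If $b$ is positive definite (resp. semidefinite) on the algebraic classes in $T(X)^{\otimes j}$ for all $j$, then $\mathrm{Hdg}_\ell(X^n)$ (resp. $\mathrm{Hdg}_{\rm num}(X^n)$) holds for all $n$.*

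*Proof* (compare [IIK, Lemma 5.5]). An ample class on $X^n$ has the form $\omega=\sum p_i^*\omega_i$ with each $\omega_i$ ample. The cohomology of $X$ is the orthogonal sum of $T(X)$ and $A^*_\ell(X)\otimes\mathbb Q_\ell$. The two projectors are algebraic, and $\omega_i$ kills $T(X)$.

Hence $A^*_\ell(X^n)$ is the orthogonal sum, over $I\subset\{1,\dots,n\}$, of the spaces
$$\{\text{algebraic classes in }T(X)^{\otimes I}\}\otimes\bigotimes_{i\notin I}A^*_\ell(X),$$
and $\omega$ acts only on the second factor. That factor satisfies the Hodge–Riemann relations: each $A^*_\ell(X)$ does by the Hodge index theorem, and the relations are stable under tensor products. On primitive classes, the form in question is thus $b$ tensored with a positive definite form. ∎

If $Y$ is a specialization of $X$, then
$$T(X)=(N\otimes\mathbb Q_\ell)\oplus T(Y),\tag{1}$$
where $N$ is the orthogonal complement of $\mathrm{NS}(X)$ in $\mathrm{NS}(Y)$. The form $b$ is positive definite on $N$, and algebraic classes specialize to algebraic classes. So either hypothesis of Lemma 2.1 passes from $Y$ to $X$.

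Let $Y$ be a K3 surface over a finite field, with Frobenius $F$ and transcendental motive $\mathfrak t$. If $Y$ is supersingular, then $T(Y)=0$. If $Y$ has finite height $h$, we use the following results of [IIK].

**(I1)** [Proposition 2.4 and §2.2.] The action of $F$ on $T(Y)$ is semisimple. Its characteristic polynomial is $Q^e$, with $Q$ irreducible over $\mathbb Q$ of degree $2d$. The roots have complex absolute value 1, are units away from $p$, and are not roots of unity. The crystalline slopes lie in $\{-1/h,0,1/h\}$, and $\pm1/h$ each have multiplicity $h$. The roots of $Q$ of negative valuation form one irreducible factor over $\mathbb Q_p$. In particular, $\rho(Y)=22-2de$ is even.

**(I2)** [Corollary 2.2, Proposition 2.7, Corollary 3.6.] On $Y^2$, numerical equivalence agrees with $\ell$-adic and crystalline homological equivalence. We have $\mathrm{End}(\mathfrak t)\otimes\mathbb Q_\ell=\mathrm{End}_F(T(Y))$, and transposition is a positive involution of $\mathrm{End}(\mathfrak t)$.

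**(I3)** [Theorem 3.10.] After a finite extension, $Y$ lifts to a projective K3 surface over the integers of a $p$-adic field. The generic fibre has complex multiplication and the same geometric Picard number as $Y$. Every element of $\mathbb Q[F]\subset\mathrm{End}(\mathfrak t)$ lifts to an algebraic correspondence.

## 3. The sign character

Fix $Y$, a prime $\ell\ne p$, and an isomorphism $\bar{\mathbb Q}_\ell\cong\mathbb C$. Enlarge the finite field so that $F$ acts trivially on $\mathrm{NS}(Y)$ and the group $\Xi$ generated by the roots of $Q$ is torsion-free.

Write $\Xi$ additively, and let $\Omega=-\Omega\subset\Xi$ be the set of the $2d$ roots. The Galois group $\Gamma$ of $Q$ acts on $\Xi$, and is transitive on $\Omega$. Let $\Lambda\cong\mathbb Z^d$ be generated by symbols $[\lambda]$ for $\lambda\in\Omega$, subject to $[-\lambda]=-[\lambda]$. Put $[0]=0$ and
$$R=\ker(\Lambda\to\Xi),\qquad\delta=\operatorname{rank}R.$$
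If $Y$ is supersingular, $\Omega$ is empty and $\delta=0$.

Fix a subspace $N\subset\mathrm{NS}(Y)$ on which $b$ is positive definite. Decompose into Frobenius eigenspaces:
$$T:=(N\otimes\mathbb C)\oplus(T(Y)\otimes\mathbb C)=T_0\oplus\bigoplus_{\lambda\in\Omega}T_\lambda .$$
Give $T_\lambda$ the degree $[\lambda]$. Then $T^{\otimes n}$ is graded by $\Lambda$, and the Tate classes span the part with degrees in $R$.

Let $\mathcal A_n$ be the $\mathbb Q$-space of algebraic classes on $Y^n$ that lie in $T^{\otimes n}$. Put $\mathbf A_n=\mathcal A_n\otimes_{\mathbb Q}\mathbb C$. This space has a conjugation $a\mapsto\bar a$ and a linear realization map
$$r:\mathbf A_n\to T^{\otimes n},$$
which is not known to be injective. The $n$ partial Frobenius maps are algebraic, so $\mathbf A_n$ is also $\Lambda$-graded, compatibly with $r$. Conjugation sends degree $\kappa$ to degree $-\kappa$. Since intersection numbers are rational,
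$$b(r\bar a,r\bar a')=\overline{b(ra,ra')}.\tag{2}$$

A *positive conjugation* of $T$ is an antilinear involution $c$ such that $b(cv,cw)=\overline{b(v,w)}$ and $\|v\|^2:=b(v,cv)>0$ for $v\ne0$. It induces one on every $T^{\otimes n}$.

**Lemma 3.1.** *The map $r$ is surjective in degree 0. There is a positive conjugation $c$, with $cT_\lambda=T_{-\lambda}$ for all $\lambda\in\Omega\cup\{0\}$, such that $r\bar a=c(ra)$ for every $a$ of degree 0.*

*Proof.* On $T_0$, take the conjugation that fixes $N$. By (I2), $\mathrm{End}(\mathfrak t)\otimes\mathbb C=\prod_{\lambda\in\Omega}\mathrm{End}(T_\lambda)$, and $f\mapsto{}^t\bar f$ is a positive antilinear involution of each factor. It is therefore the adjoint involution of a positive definite hermitian form $\langle\,,\rangle$ on $T_\lambda$.

Choose one $\lambda$ from each pair $\pm\lambda$. Define $c:T_\lambda\to T_{-\lambda}$ by $b(v,cw)=\langle v,w\rangle$, and define $c$ on $T_{-\lambda}$ as the inverse map. This is a positive conjugation, and $\bar f=cfc$.

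Let $\mathbf B\subset\mathbf A_n$ be spanned by the permuted tensor products of elements of $N$ and of $\mathrm{End}(\mathfrak t)\subset\mathcal A_2$. The required formula holds on $\mathbf B$. In a tensor of degree 0 the nonzero weights pair off, so $r(\mathbf B)$ is the whole degree 0 part of $T^{\otimes n}$. For $a$ of degree 0 and $a'\in\mathbf B$, equation (2) gives
$$b(r\bar a,r\bar a')=b(c\,ra,c\,ra')=b(c\,ra,r\bar a').$$
Since $b$ is nondegenerate in degree 0, we get $r\bar a=c(ra)$. ∎

Call $\kappa\in\Lambda$ *effective* if $ra\ne0$ for some $a$ of degree $\kappa$ in some $\mathbf A_n$. The effective degrees form a submonoid of $R$. Let $R_1$ be the group of those $\kappa$ for which both $\kappa$ and $-\kappa$ are effective.

**Lemma 3.2.** *If $\kappa$ is effective, then $r$ is surjective in degree $\kappa$ for every $n$.*

*Proof.* Take $a$ of degree $\kappa$ with $ra\ne0$. Every tensor of degree $\kappa$ is a contraction of $ra$ with a tensor of degree 0. The latter lies in the image of $r$, and contractions are algebraic. ∎

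**Proposition 3.3.** *There is a homomorphism $\tau:R_1\to\mathbb R^\times$ such that*
$$r\bar a=\tau(\kappa)\,c(ra)\quad\text{for all $a$ of degree }\kappa\in R_1.\tag{3}$$
*For $Z\in\mathcal A_n$ with homogeneous components $Z_\kappa\in\mathbf A_n$, we have*
$$b(Z,Z)=\sum_{\kappa\in R_1}\tau(\kappa)\,\|rZ_\kappa\|^2.\tag{4}$$

*Proof.* Fix $a'$ of degree $-\kappa$ with $ra'\ne0$. For any $a$ of degree $\kappa$, Lemma 3.1 applied to $a\otimes a'$ gives
$$r\bar a\otimes r\bar a'=c(ra)\otimes c(ra').$$
Taking one $a$ with $ra\ne0$ shows that $r\bar a'=\tau(\kappa)^{-1}c(ra')$ for some $\tau(\kappa)\in\mathbb C^\times$. Then (3) follows for every $a$.

Tensor products show that $\tau$ is a homomorphism. Applying (3) twice gives $\tau(-\kappa)\overline{\tau(\kappa)}=1$, so $\tau$ is real.

Finally, $b(Z,Z)=\sum_\kappa b(rZ_\kappa,rZ_{-\kappa})$ and $Z_{-\kappa}=\overline{Z_\kappa}$. If $\kappa\notin R_1$, one of the two realizations vanishes. This gives (4). ∎

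By Lemma 2.1, positivity of $\tau$ implies $\mathrm{Hdg}_{\rm num}$ for all powers of $Y$. If in addition every effective degree lies in $R_1$, it implies $\mathrm{Hdg}_\ell$. Both conditions hold trivially when $\delta=0$.

## 4. Surfaces with one relation

**Lemma 4.1.** *If $d\le2$, then $\delta=0$. We have $\delta\le1$ if $d=4$, or if $|\Gamma|$ is divisible by an odd prime $q>d/2$. In particular, $\delta\le1$ for $d\in\{3,4,5,7\}$.*

*Proof.* If $\Xi$ has rank 1, then $\Gamma$ acts on it by $\pm1$, so $d=1$. Thus $\operatorname{rank}\Xi=d-\delta\ge2$ whenever $d\ge2$. This proves the first assertion.

Suppose $d=4$ and $\delta=2$. The eight points of $\Omega$ lie on a circle in the plane $\Xi_{\mathbb R}$, for a $\Gamma$-invariant metric. A $p$-adic valuation is a nonzero linear form on this plane that takes at most three values on $\Omega$. But three lines meet a circle in at most six points, a contradiction.

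Now let $g\in\Gamma$ have odd prime order $q>d/2$. It acts on the $d$ pairs $\pm\lambda$ as a single $q$-cycle. As a representation of $\langle g\rangle$, the space $\Lambda_{\mathbb Q}\cong R_{\mathbb Q}\oplus\Xi_{\mathbb Q}$ is the sum of the irreducible representation $\mathbb Q(\zeta_q)$ and a trivial one. So $g$ acts trivially on one of $R_{\mathbb Q}$ and $\Xi_{\mathbb Q}$. The normal subgroup $\Gamma'$ generated by $g$ then does too.

The orbits of $\Gamma'$ on the pairs have equal size, at least $q$, so there is only one. Hence $\dim\Lambda_{\mathbb Q}^{\Gamma'}\le1$. Since $\operatorname{rank}\Xi\ge2$, we conclude that $\delta\le1$. The last assertion follows because $d$ divides $|\Gamma|$. ∎

### Proof of Theorem 2

Take $N=0$.

**Step 1: the determinant motive.** Let $\kappa_0$ generate $R$. The group $\Gamma$ preserves $\kappa_0$ up to sign, so its coordinates have equal absolute values. As $R$ is saturated,
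$$\kappa_0=\sum_{\lambda\in\Phi}[\lambda],\qquad\Omega=\Phi\sqcup-\Phi.$$
Complex conjugation sends $\kappa_0$ to $-\kappa_0$, so the stabilizer of $\kappa_0$ defines an imaginary quadratic field $E$. The stabilizer of any $\lambda\in\Omega$ fixes $\kappa_0$. Thus $E$ embeds in $\mathbb Q[F]$, and its two eigenspaces on $T$ are
$$T^\pm=\bigoplus_{\lambda\in\pm\Phi}T_\lambda .$$
Each has dimension $s=de$. Transposition induces conjugation on $E$, so in every realization $b$ is the trace of an $E$-hermitian form.

For $m\ge1$, let $\Delta_m\subset\mathfrak t^{\otimes sm}$ be the rank 2 motive with complex realization
$$({\textstyle\bigwedge^s}T^+)^{\otimes m}\oplus({\textstyle\bigwedge^s}T^-)^{\otimes m}.$$
Its projector is built from permutations and elements of $E$, so it is algebraic. Its two lines have degrees $\pm em\kappa_0$. In every realization, $\Delta_m$ is the $m$-th tensor power over $E$ of the hermitian determinant line. The forms agree up to a positive rational constant that is independent of the realization.

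Choose a lift as in (I3), and let $T_B$ be its transcendental Betti cohomology. The form $b$ on $T_B$ has signature $(2s-2,2)$, so the hermitian form has signature $(s-1,1)$. The quadratic form on the Betti realization of $\Delta_m$ is therefore isometric to
$$\eta\cdot\mathrm{Nm}_{E/\mathbb Q},\qquad\eta\in\mathbb Q^\times,\quad\operatorname{sign}\eta=(-1)^m.\tag{5}$$
For each prime $v\ne p$, the $v$-adic realization is the scalar extension of this form.

**Step 2: the prime $p$.** Put $E_p=E\otimes\mathbb Q_p$ and $V=T_B\otimes\mathbb Q_p$. Let $(D,\varphi)$ be the crystalline realization of $\mathfrak t$ over $W(\bar{\mathbb F}_p)[1/p]$.

*Claim. $E_p$ is a field, and the hermitian $E_p$-lines $\det_EV$ and $(\det_ED)^{\varphi=1}$ differ by the nontrivial element of $\mathbb Q_p^\times/\mathrm{Nm}\,E_p^\times$.*

The crystalline comparison theorem relates $V$ and $D$ compatibly with $b$ and $\mathbb Q[F]$. The idempotents of $\mathbb Q[F]\otimes\mathbb Q_p$ give corresponding decompositions
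$$V=V_+\oplus V_0\oplus V_-,\qquad D=D_+\oplus D_0\oplus D_-.$$
Here $D_0$ has slope 0, and $D_\pm$ is simple of rank $h$ and slope $\pm1/h$. The outer summands are isotropic, dual to each other, and orthogonal to the middle one.

The Hodge filtration has jumps $-1,0,1$, and the outer jumps have multiplicity one. By weak admissibility they occur in $D_\pm$. Thus $D_0$ has slope 0 and trivial filtration, so $V_0=D_0^{\varphi=1}$ as hermitian spaces.

Suppose $E_p=\mathbb Q_p\times\mathbb Q_p$. It would act on the simple object $D_+$ through one factor, and on the dual $D_-$ through the other. Then $\det_ED$ would have slopes $\pm1$. But $F$ acts trivially on it, since $e\kappa_0\in R$. So $E_p$ is a field, and $h$ is even.

Let $P=\det_ED_+$. It is an isocrystal of rank 2 and slope $(h/2)(1/h)=1/2$. The hermitian pairing identifies $\det_E(D_+\oplus D_-)$ with the space of $E$-antilinear endomorphisms of $P$. Under this identification, the hermitian form is
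$$x\mapsto(-1)^{h/2}\,x\circ x,$$
as one checks on a basis of $D_+$ together with the dual basis of $D_-$.

The $\varphi$-invariant $x$ are the $E_p$-antilinear elements of $\mathrm{End}_\varphi(P)$, which is the quaternion *division* algebra over $\mathbb Q_p$. The square of a nonzero such element is not a norm from $E_p$.

The same formula describes $\det_E(V_+\oplus V_-)$, with $P$ replaced by an $E_p$-line. There $x\circ x$ is a norm. This proves the claim.

**Step 3: reciprocity.** Let $z$ be an algebraic cycle in $\Delta_m$ with $\xi=b(z,z)\ne0$. Its $v$-adic class shows that $\xi/\eta$ is a local norm from $E$ at every prime $v\ne p$. Its crystalline class is $\varphi$-invariant, so by the claim the norm residue symbol of $\xi/\eta$ at $p$ is $(-1)^m$. Hilbert reciprocity gives $\operatorname{sign}(\xi/\eta)=(-1)^m$. By (5), $\xi>0$.

Now let $m\kappa_0\in R_1$ with $m\ge1$. By Lemma 3.2, algebraic classes span the realization of $\Delta_m$, so such a $z$ exists. By (4), $\xi$ has the sign of $\tau(m\kappa_0)^e$. Since $e$ is odd, $\tau(m\kappa_0)>0$. Thus $\tau>0$, which proves $\mathrm{Hdg}_{\rm num}$ for all powers.

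**Step 4: non-split primes.** Suppose that $\ell$ does not split in $E$, and that $m\kappa_0$ is effective with $m\neq0$. By Lemma 3.2, the $\ell$-adic realization of $\Delta_{|m|}$ contains a nonzero algebraic class. The form (5) is anisotropic over $\mathbb Q_\ell$, so this class has nonzero square. Hence $em\kappa_0\in R_1$, and
$$-m\kappa_0=-em\kappa_0+(e-1)m\kappa_0$$
is effective. So every effective degree lies in $R_1$, which proves $\mathrm{Hdg}_\ell$ for all powers.

**Step 5: Picard number 16.** Here $d=3$ and $e=1$. We use Floccari's theorem [Fl, Theorem 5.11]: the Kuga–Satake correspondence of a projective complex K3 surface is algebraic if its rational transcendental space embeds isometrically in $\mathsf U^3\oplus\langle-m\rangle$ for some positive integer $m$. Here $\mathsf U$ is the hyperbolic plane.

The space $T_B$ is indefinite of dimension 6, so it has an isotropic vector. The $E$-line through that vector is totally isotropic. With the cup product form, we therefore have $T_B\cong\mathsf U^2\oplus\langle-a,-m\rangle$ for positive integers $a,m$. So Floccari's theorem applies to the lift.

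Let $A$ be the Kuga–Satake variety, with $H^1(A)=\mathrm{Cl}^+(T_B)$. The correspondence $T_B\to\mathrm{End}\,H^1(A)$ sends $v$ to $x\mapsto vxv_0$, for a fixed non-isotropic vector $v_0$. Composing three copies and antisymmetrizing gives an algebraic map
$$\mu:{\textstyle\bigwedge^3}T_B\to\mathrm{End}\,H^1(A).$$
It pulls the trace form back to a nonzero multiple of $b$. So a multiple of its transpose is an algebraic left inverse.

The variety $A$ has complex multiplication, so it has good reduction $A_0$ after a finite extension. Specialize $\mu$ and its left inverse. The image of $\Delta_1$ in $\mathrm{End}\,H^1(A_0)$ consists of Tate classes. These lie in the span of algebraic classes by Tate's theorem on endomorphisms [Ta]. Applying the left inverse shows that algebraic classes span the realization of $\Delta_1$.

Thus $R_1=R$ for every $\ell$. Since $\tau>0$, we get $\mathrm{Hdg}_\ell$ for all powers. Lemma 3.2 gives the Tate conjecture for all powers. ∎

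## 5. Monodromy: proof of Theorem 3

We may assume $T(X)\ne0$. Put $T=T(X)\otimes\mathbb C$, so $\dim T\le21$. After a finite extension of $k$, spread $X$ out over a smooth variety $S$ so that the Zariski closure $G\subset\mathrm{SO}(T)$ of the image of $\pi_1(S)$ is connected.

The group $G$ is reductive. Indeed, its geometric monodromy subgroup is normal and reductive [De, 3.4.1], and Frobenius elements are semisimple. The Tate conjecture for divisors on K3 surfaces over finitely generated fields [MP, KM] gives $T^G=0$.

### 5.1. The weights of $T$

**Lemma 5.1** (Serre's argument). *There is a closed point $x\in S$ whose Frobenius $F_x$ generates a Zariski dense subgroup of a maximal torus $H$ of $G$.*

*Proof.* The eigenvalues $\alpha_i$ of $F_x$ generate a number field of bounded degree. So one integer $w\geq1$ kills all roots of unity in all these fields.

By (I1) and Kronecker's theorem, $\prod\alpha_i^{a_i}$ is a root of unity if and only if $\sum a_iv(\alpha_i)=0$ for every valuation $v$ above $p$. Each vector $(v(\alpha_i))_i$ is proportional to one with entries in $\{0,\pm1\}$. Hence the Zariski closures of the groups $\langle F_x^w\rangle$ fall into finitely many $\mathrm{GL}(T)$-conjugacy classes of tori.

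For each such torus of dimension less than $\operatorname{rank}G$, consider the $g\in G$ such that $g^w$ has the characteristic polynomial of an element of that torus. These $g$ form a proper closed subset of $G$. By Chebotarev's theorem, some $F_x$ avoids these finitely many subsets. It is semisimple, so it lies in a maximal torus, and it generates a dense subgroup there. ∎

Let $Y$ be the fibre at $x$. Apply §3 to $Y$, with $N$ as in (1). Evaluation at $F_x$ identifies $X^*(H)$ with $\Xi$. Then $T_0\oplus\bigoplus T_\lambda$ is the weight decomposition of $T$, and $\Omega$ is the set of nonzero weights. Let $W$ be the Weyl group.

Hypothesis (1) of Theorem 3 gives $T_0\ne0$. So it suffices to treat two cases:

* **(A)** $T_0\ne0$.
* **(B)** $T_0=0$ and $T$ is irreducible.

**Lemma 5.2.** *The nonzero weights of each irreducible constituent $U$ of $T$ form one $W$-orbit. In case (A), $\operatorname{Lie}G$ acts on each $U$ through a simple ideal, and the nonzero weights of $U$ are the short roots of that ideal.*

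In a simply laced root system, all roots count as short.

*Proof.* The form $\sum_{\lambda\in\Omega}\lambda(y)^2$ on $X_*(H)_{\mathbb R}$ is positive definite and invariant under both $W$ and $\Gamma$. Since $\Gamma$ is transitive on $\Omega$, all nonzero weights have the same length for the dual form. A weight of $U$ outside the orbit of the highest weight is strictly shorter, so it is zero. This proves the first assertion. In particular, two constituents that share a nonzero weight are isomorphic.

We now use the existence of companions [La, Dr]. Let $U$ be an irreducible lisse $\bar{\mathbb Q}_\ell$-sheaf on $S$ whose Frobenius eigenvalues are algebraic and are units away from $p$. Then for each $\sigma\in\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$ there is an irreducible lisse sheaf $U^\sigma$ with the $\sigma$-conjugate eigenvalues. (One twists by a constant character to reduce to the case of finite-order determinant.)

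Since $T$ has rational Frobenius polynomials, Chebotarev's theorem shows that $U\mapsto U^\sigma$ permutes its constituents. Evaluating at $x$, we see that the weights of $U^\sigma$ are the $\sigma$-conjugates of those of $U$. Every constituent has a nonzero weight, because $T^G=0$. So the constituents are all conjugate to one another. In case (A), they therefore all have the weight 0.

For such a $U$, some root vector acts nontrivially on the zero weight space. So some root is a weight, and the nonzero weights form one orbit of roots. Those roots are short, since the adjoint representation also has the short roots as weights. ∎

In case (A), the simple algebra is $\mathfrak{so}(U)$ with $\dim U$ odd, or, since $\dim U\le21$, it is in the following table.

| Simple algebra $\mathfrak s$ | $\dim U$ | System of short roots | $\mathfrak{so}(U)/\mathfrak s$ |
|---|---|---|---|
| $\mathfrak g_2$ | 7 | $A_2$ | $7$ |
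| $\mathfrak{sl}_3$ | 8 | $A_2$ | $10\oplus10^\vee$ |
| $\mathfrak{sp}_6$ | 14 | $A_3$ | $70$ |
| $\mathfrak{sl}_4$ | 15 | $A_3$ | $45\oplus45^\vee$ |

The last column is the standard decomposition into irreducible modules, labelled by dimension. The modules $10$ and $45$ are not self-dual. Any Lie algebra between $\mathfrak s$ and $\mathfrak{so}(U)$ acts irreducibly on $U$. It is therefore semisimple, and so self-dual as an $\mathfrak s$-module. Hence **in each row, $\mathfrak s$ is a maximal subalgebra of $\mathfrak{so}(U)$**.

In both cases (A) and (B) the constituents are self-dual, so $-\lambda\in W\lambda$ for all $\lambda\in\Omega$. Consequently
$$\sum_{w\in W}w\kappa=0\quad\text{for all }\kappa\in\Lambda.\tag{6}$$

### 5.2. Positivity

Let $Z\in T^{\otimes n}$ be a nonzero algebraic class on $X^n$. By Lemma 2.1, we must show that $b(Z,Z)>0$.

Let $M\subset\mathrm O(T)$ be the stabilizer of $Z$. It contains $G$, because $Z$ is defined over a finite extension of $k$ and $G$ is connected. By specialization, $Z\in\mathcal A_n$.

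Let $L=\mathrm{Hom}(\Lambda,\mathbb C^\times)$. It is a subtorus of $\mathrm{SO}(T)$ containing $H$, where $t\in L$ acts on $T_\lambda$ by the scalar $t(\lambda):=t([\lambda])$. Let $L_c$ and $H_c$ be the maximal compact subgroups of $L$ and $H$.

**Step 1. There are $u\in L_c$ and a positive conjugation $c$, with $cT_\lambda=T_{-\lambda}$, such that $J=uc$ fixes $Z$.**

Suppose $rZ_\kappa\ne0$. Since the normalizer of $H$ in $G$ fixes $Z$, we have $rZ_{w\kappa}\ne0$ for all $w\in W$. By (6), $-\kappa=\sum_{w\ne1}w\kappa$ is effective. So $\kappa\in R_1$.

Extend $\tau$ to an element $t\in L$, and let $c$ be as in Lemma 3.1. By (3), the map $t^{-1}c$ sends $rZ_\kappa$ to $rZ_{-\kappa}$. So it fixes $Z$. Write $t^{-1}=ut_+$, with $u\in L_c$ and $t_+$ positive real. Then $t_+c$ is again a positive conjugation, and we rename it $c$.

The antilinear map $J$ normalizes $M$ and commutes with $L_c$. Also $J^2=u^2\in M$.

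**Step 2. $M$ is reductive.**

Suppose its unipotent radical is nontrivial, and let $T'\subsetneq T$ be its space of fixed vectors. The radical fixes a nonzero vector of the stable subspace $T'^\perp$. So $T'\cap T'^\perp$ is a nonzero totally isotropic subspace, stable under $H$ and $J$. It contains a nonzero weight vector $v$. But $|b(v,Jv)|=\|v\|^2\ne0$, a contradiction.

**Step 3. The element $u$ normalizes $M$.**

The real Lie group $M\cup MJ$ has finitely many components. The elements of $H_c$ and $J$ generate a relatively compact subgroup. Choose a maximal compact subgroup $K$ of $M\cup MJ$ containing them. Then $K\cap M$ is maximal compact in $M$, and hence Zariski dense by Step 2.

The maximal compact subgroups of $\mathrm O(T)\cup\mathrm O(T)c$ are the centralizers of positive conjugations. So $K$ commutes with some positive conjugation $c'$.

Since $c'$ commutes with $H_c$, it maps $T_\lambda$ to $T_{-\lambda}$. Thus $cc'$ preserves the weight spaces and commutes with $u$. The identity $b(v,c(cc'w))=b(v,c'w)$ shows that $cc'$ is a positive self-adjoint operator for the hermitian form defined by $c$. On the other hand, $Jc'=u\cdot cc'$ lies in a compact group, so its eigenvalues have absolute value 1. It follows that $cc'=1$.

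Thus $c$ centralizes $K\cap M$, and so normalizes $M$. Hence $u=Jc$ normalizes $M$.

**Step 4. The element $u$ lies in $M$.**

*Case (A).* Write $T=\bigoplus_iU_i\otimes N_i$, with the $U_i$ irreducible and pairwise non-isomorphic. This decomposition is orthogonal. By Lemma 5.2, the $U_i$ correspond to distinct simple ideals $\mathfrak g_i$, and $\Omega$ is the disjoint union of their sets $\Omega_i$ of short roots. Accordingly $u=\prod u_i$, where $u_i\in\mathrm{SO}(U_i)$ acts on the first factor of $U_i\otimes N_i$. We show that each $u_i$ lies in $M$.

If $\mathfrak{so}(U_i)\subset\operatorname{Lie}M$, this is clear. Otherwise $\mathfrak g_i$ is in the table, and maximality gives
$$\operatorname{Lie}M\cap\mathfrak{so}(U_i)=\mathfrak g_i .$$
By Step 3, $u$ normalizes this intersection. It commutes with $H$, so it preserves every root line of $\mathfrak g_i$.

Suppose $\lambda=\mu+\nu$ with $\lambda,\mu,\nu\in\Omega_i$. By $\mathfrak{sl}_2$-theory, a root vector for $\lambda$ induces nonzero maps
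$$(U_i)_0\to(U_i)_\lambda\qquad\text{and}\qquad(U_i)_{-\nu}\to(U_i)_\mu .$$
Conjugation by $u$ multiplies these by $u(\lambda)$ and by $u(\mu)u(\nu)$ respectively. Hence $u(\lambda)=u(\mu)u(\nu)$.

As $\Omega_i$ has type $A_2$ or $A_3$, these identities say that $u|_{\Omega_i}$ extends to a homomorphism $\mathbb Z\Omega_i\to\mathbb C^\times$. So $u_i\in H\subset M$.

*Case (B).* Let $H'\supset H$ be a maximal torus of $M^\circ$. It preserves the $H$-weight spaces, so it commutes with $u$. An automorphism of a connected reductive group that is trivial on a maximal torus is conjugation by an element of that torus. By Step 3 and Schur's lemma, $u\in\pm H'$.

The centre of $G$ acts on $T$ by scalars $\pm1$. If it acted trivially, the highest weight would lie in the root lattice, and 0 would be a weight. So $-1\in G$, and $u\in M$.

**Conclusion.** Both $J$ and $u$ fix $Z$, so $c=u^{-1}J$ fixes $Z$. Therefore
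$$b(Z,Z)=b(Z,cZ)=\|Z\|^2>0.$$
This proves Theorem 3. ∎

## 6. Proof of Theorem 1

Algebraic classes and Picard numbers do not change under extension of algebraically closed fields. So we may assume that $X$ is defined over a finitely generated field. In §§3–4 we verified the hypotheses of Lemma 2.1 for $Y$, and these pass to $X$ whenever $Y$ is a specialization of $X$.

* **$\rho$ odd.** Every specialization has even Picard number, which is therefore larger than $\rho$. Apply Theorem 3(1).

* **$\rho\ge16$.** Any specialization $Y$ has $de\le3$. By Lemma 4.1, either $\delta=0$, or $(d,e,\delta)=(3,1,1)$ and $\rho(Y)=16$. Apply Proposition 3.3 or Theorem 2.

* **$\rho=12$ or $14$.** Any specialization has $de\le5$. If $d\le2$, then $\delta=0$. Otherwise $e=1$ and $\delta\le1$ by Lemma 4.1. Apply Proposition 3.3 or Theorem 2.

* **$\rho=8$.** If every specialization has larger Picard number, apply Theorem 3(1). Otherwise some specialization has $de=7$. Then $e$ is odd and $\delta\le1$, and we conclude as before.

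* **Height 7.** The height is constant on a dense open subset of the base of a model, so some specialization has height 7. By (I1), $e$ divides 7. If $e=7$, then $d=1$ and $\delta=0$. If $e=1$, then $Q$ has an irreducible factor of degree 7 over $\mathbb Q_p$, so 7 divides $|\Gamma|$. Since $d\le10$, Lemma 4.1 gives $\delta\le1$, and we conclude as before. ∎
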